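\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\mc}{mc}
\DeclareMathOperator{\occ}{occ}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\aut}{aut}
\numberwithin{equation}{section}

\title[The maximum cut of sparse random graphs]{A central limit theorem for the maximum cut of sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

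\begin{abstract}
The size of a maximum cut in the unweighted Erd\H{o}s-R\'enyi random graph with average degree $c$ is shown to be asymptotically normal for every $c>0$. If the number of edges is fixed, a non-degenerate central limit theorem holds for every $c>1$. In addition, the fluctuations are identified with those of a linear combination of tree counts, and the limiting density of the maximum cut is shown to be continuously differentiable in $c$. The proof combines the chaotic decomposition of Rademacher functionals with a comparison theorem for ground states and needs no decay of correlations.
\end{abstract}

\maketitle

\section{Introduction}

The discrete Malliavin-Stein method reduces normal approximation for a function of independent bits to estimates for its discrete gradients. Krokowski, Reichenbachs and Th\"ale \cite{KRT} obtained a second-order Poincar\'e inequality in this way and applied it to sub-graph counts, vertex degrees and percolation on trees. Their bounds have since been sharpened and extended, see \cite{ERTZ,PS}. In these applications, the effect of changing one bit can be read off from a small neighbourhood of that bit.

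Much less is known about the optimal values of combinatorial problems, although many of them are believed to be asymptotically normal, cf.\ \cite{Cao,ChaSurvey}. On sparse random graphs, the general theorems of Cao \cite{Cao} and of Sturm and Wemheuer \cite{SW} assume that the discrete gradient has a good local approximation. The central limit theorem for the matching number \cite{GKSS} rests on a leaf-removal algorithm, and the fluctuations of the Ising free energy have been determined in the ferromagnetic case \cite{CKRZZ}. Hard optimization problems are expected to behave like spin glasses, in which a single edge can change the optimizer at a positive fraction of the vertices. In such a regime, central limit theorems are available for fully connected Gaussian models with an external field \cite{CDP,CS}, where the Parisi formula can be used.

\medskip

This paper deals with the \textit{maximum cut} $\mc(G)$, the largest number of edges in a bipartite sub-graph of $G$. Let $G(n,p)$ be the \textit{Erd\H{o}s-R\'enyi random graph} and suppose that $np\to c\in(0,\infty)$. Bayati, Gamarnik and Tetali \cite{BGT} proved the existence of the limit
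\begin{equation}\label{eq:f}
f(c):=\lim_{n\to\infty}\frac1n\,\E[\mc(G(n,p))]\,.
\end{equation}
One has $f(c)=c/2$ for $c\leq1$ and $f(c)<c/2$ for $c>1$, see \cite{CGHS,GKK}. The behaviour of $f$ for large $c$ was found in \cite{DMS}, and variational formulae of M\'ezard-Parisi type have recently been established for diluted spin models \cite{OAI,PanMP,PanPotts}. These results concern the first order. The limit law of the distance from bipartiteness is known near the phase transition \cite{DMRR}, but we are not aware of a limit law for the maximum cut for any fixed $c>1$. Our main result provides one for all $c$. We write $d_K$ for the Kolmogorov distance and $\mathcal N$ for a standard Gaussian random variable.

\begin{theorem}\label{thm:Gnp}
For every $c>0$ there is a constant $\gamma(c)\in(0,c/2]$ with the following property. If $np\to c$ and $F_n:=\mc(G(n,p))$, then
$$\frac{\Var[F_n]}{n}\to\gamma(c)\qquad\text{and}\qquad d_K\Big(\frac{F_n-\E[F_n]}{\sqrt{\Var[F_n]}},\mathcal N\Big)\to0\,.$$
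Moreover, uniformly in $j\in\mathbb Z$,
$$\PP(F_n=j)=\frac{1}{\sqrt{2\pi\gamma(c)n}}\exp\Big(-\frac{(j-\E[F_n])^2}{2\gamma(c)n}\Big)+o(n^{-1/2})\,.$$
\end{theorem}

Part of this variance is due to the random number of edges. It is removed by passing to the \textit{uniform random graph} $G(n,m)$ with $m$ edges. Gaussian fluctuations of order $\sqrt n$ persist in the whole supercritical phase.

\begin{theorem}\label{thm:Gnm}
For every $c>1$ there is a constant $\gamma_0(c)>0$ with the following property. If $2m/n\to c$ and $F_{n,m}:=\mc(G(n,m))$, then
$$\frac{\Var[F_{n,m}]}{n}\to\gamma_0(c)\qquad\text{and}\qquad d_K\Big(\frac{F_{n,m}-\E[F_{n,m}]}{\sqrt{\Var[F_{n,m}]}},\mathcal N\Big)\to0\,.$$
\end{theorem}

Both theorems follow from the fact that the maximum cut fluctuates like a \textit{linear combination of tree counts}. Let $I_e$ indicate the presence of the edge $e$ in $G(n,p)$, and put $\xi_S:=\prod_{e\in S}(I_e-p)$ for a set $S$ of potential edges. Sums over $T$ run over the isomorphism classes of trees with $e(T)\geq1$ edges, and $\aut(T)$ is the number of automorphisms of $T$.

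\begin{theorem}\label{thm:Trees}
There are continuous functions $\delta_T:(0,\infty)\to\mathbb R$ such that, whenever $np\to c$,
$$\lim_{L\to\infty}\limsup_{n\to\infty}\frac1n\,\E\Big[\Big(F_n-\E[F_n]-\sum_{e(T)\leq L}\delta_T(c)\sum_{S\cong T}\xi_S\Big)^2\Big]=0\,.$$
The function $f$ is continuously differentiable on $(0,\infty)$ with $f'=\delta_{K_2}/2$, and
$$\gamma(c)=\sum_T\frac{c^{e(T)}}{\aut(T)}\,\delta_T(c)^2\,,\qquad\gamma_0(c)=\gamma(c)-2cf'(c)^2\,.$$
\end{theorem}

Our arguments use compactness and, unlike those of \cite{KRT}, give no rate of convergence.

\medskip

We briefly describe the proof. By the chaotic decomposition, it is enough to show that the average gain from attaching a small tree at random vertices hardly depends on the realization of the graph. The interpolation method does not control this gain. It only restricts the frequencies of local patterns in nearly optimal cuts. Passing from frequencies to gains is the main difficulty, because the model has neither continuous weights nor an external field. This is achieved in Theorem \ref{thm:Comparison}, where vertices of high degree serve as measuring devices. They obey a dichotomy. Either they can be used to build frozen spins, or they respond to perturbations according to an exact exponential formula. In both cases the frequencies determine the gains.

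Several ingredients are taken from earlier work. The expansion into sub-graph counts is due to Janson \cite{Jan}. Our phases are zero-temperature versions of the stochastically stable states and spin distributions of \cite{AC,PanSpin}, and Proposition \ref{prop:Indep} is proved by the convexity argument behind the Ghirlanda-Guerra identities \cite{GG}. Proposition \ref{prop:Frequencies} adapts the interpolation method \cite{BGT,FL,GT,Sal} and the scheme of Aizenman, Sims and Starr \cite{ASS}. The link between small fluctuations and noise sensitivity is familiar from \cite{BKS,ChaBook}. Exponential tails of stationary particle systems appear in \cite{RA}, and our parameter $y$ corresponds to the one in the cavity method of \cite{MP}.

Section \ref{sec:Prelim} introduces phases and their basic properties. Vertices of high degree are analysed in Section \ref{sec:Probes}, and the comparison theorem is proved in Section \ref{sec:Comparison}. In Section \ref{sec:ER} we apply it to the random graph and deduce Theorems \ref{thm:Gnp}, \ref{thm:Gnm} and \ref{thm:Trees}.

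\section{Preliminaries}\label{sec:Prelim}

\subsection{Set-up}

Put $q:=1-p$. For a function $F$ of $G(n,p)$ let $\Delta_eF(G):=F(G+e)-F(G-e)$ and $\Delta_S:=\prod_{e\in S}\Delta_e$. The variables $\xi_S$ are orthogonal with $\E[\xi_S^2]=(pq)^{|S|}$. The chaotic decomposition and Stroock's formula \cite[Section 2]{KRT} give $F=\sum_S\widehat F(S)\xi_S$ with $\widehat F(S)=\E[\Delta_SF]$, and
\begin{equation}\label{eq:Poincare}
\Var[F]\leq\sum_S|S|\,(pq)^{|S|}\widehat F(S)^2=pq\sum_e\E[(\Delta_eF)^2]\,.
\end{equation}
In particular, $\Var[F]=\cO(n)$ if $np$ and the differences $\Delta_eF$ are bounded.

For a multigraph $G$ and spins $\sigma\in\{\pm1\}^{V(G)}$ we put
$$H_G(\sigma):=-\sum_{uv\in E(G)}\sigma_u\sigma_v\,,\qquad H^*(G):=\max_\sigma H_G(\sigma)\,.$$
Then $\mc(G)=(e(G)+H^*(G))/2$.

\subsection{Gadgets and phases}

Fix a countably infinite set of \textit{sites}. A \textit{cavity function} $W$ gives a value $W(\tau)\in[-\infty,0]$ to each assignment $\tau$ of spins to finitely many sites. We require that the empty assignment has value $0$, and that $W(\tau)$ is the maximum of $W$ over the two extensions of $\tau$ to any further site. The cavity functions form a compact metrizable space under pointwise convergence.

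A \textit{gadget} is a real function $X(\tau,\eta)$ of the spins $\tau$ at finitely many sites and of an internal variable $\eta$ with finitely many values. Its supremum norm is $\|X\|$ and its value is
$$M(X):=\max_{\tau,\eta}\big(W(\tau)+X(\tau,\eta)\big)\,.$$
A maximizing configuration is called an \textit{optimum}. By $X\oplus Y$ we denote the sum of two gadgets placed on disjoint sites with separate internal variables, and $kX:=X\oplus\cdots\oplus X$ consists of $k$ copies. For assignments $\tau'$ on sites not used by $X$, put
$$W^X(\tau'):=\max_{\tau,\eta}\big(W(\tau,\tau')+X(\tau,\eta)\big)-M(X)\,.$$

A \textit{phase} is the law of a random cavity function $W$ with two properties. It is invariant under finite permutations of the sites, and for every gadget $X$ the function $W^X$ has the same law as the restriction of $W$ to the sites not used by $X$. We call the second property \textit{stationarity}. It implies that
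\begin{equation}\label{eq:Stat}
\big(M(X\oplus Y_j)-M(X)\big)_{j\leq r}\overset{d}{=}\big(M(Y_j)\big)_{j\leq r}
\end{equation}
for all gadgets $Y_1,\ldots,Y_r$ avoiding the sites of $X$. In particular, $\E[M(\,\cdot\,)]$ is additive under $\oplus$. The phase with $W\equiv0$ is called \textit{trivial}.

We also admit random gadgets. They are independent of $W$, take countably many values and satisfy $\E[\|X\|]<\infty$. Their copies are independent.

An \textit{event} $A$ of a gadget $X$ is a set of configurations $(\tau,\eta)$. We put
$$p^-(X,A):=\PP(\text{every optimum lies in }A)\,,\qquad p^+(X,A):=\PP(\text{some optimum lies in }A)\,.$$
These are the left and the right derivative at $0$ of the convex function $t\mapsto\E[M(X+t\1_A)]$.

We note that
\begin{equation}\label{eq:Nontrivial}
\PP\big(M(\tau_1)\neq M(-\tau_1)\big)>0\qquad\text{in every non-trivial phase.}
\end{equation}
Indeed, otherwise $W$ vanishes almost surely on assignments of one site. Suppose that it vanishes on assignments of $d$ sites, and let $X$ be the indicator of one such assignment $\tau$. Since $W^X$ vanishes on one site, $W$ vanishes on both extensions of $\tau$. By induction, $W\equiv0$.

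Phases arise from graphs as follows. Let $G$ be a multigraph with a non-empty set of distinguished vertices, its \textit{ports}. Unless stated otherwise, all vertices are ports. To \textit{attach} a gadget $X$, we identify its sites with independent uniformly chosen ports and add $X$ to $H_G$. The maximum of the sum is denoted by $H^*(G+X)$. Enumerate all rational-valued functions of finitely many spins, and let $P_K$ consist of independent ${\rm Poisson}(K)$ numbers of copies of each of the first $K$ of them. Given further independent uniform ports $u_i$, one for each site, we define
$$W_{G,K}(\tau):=\max\{(H_G+P_K)(\sigma):\sigma_{u_i}=\tau_i\text{ for all sites $i$ of }\tau\}-H^*(G+P_K)\,.$$
For this cavity function,
\begin{equation}\label{eq:Increment}
M(X)=H^*(G+P_K+X)-H^*(G+P_K)\,.
\end{equation}

\begin{proposition}\label{prop:Existence}
For arbitrary random multigraphs $G_K$ with ports, every limit point of the laws of $W_{G_K,K}$, as $K\to\infty$, is a phase.
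\end{proposition}

\begin{proof}
Invariance under permutations is clear. If $X$ is one of the first $K$ functions of our list, then $W_{G_K,K}^X$ is the cavity function obtained by adding one more copy of $X$ to $P_K$. This changes the law of $P_K$ by $\cO(K^{-1/2})$ in total variation. Since $W\mapsto W^X$ is continuous, the limit is stationary under $X$. For a general gadget, maximize over the internal variable and approximate by rational-valued functions.
\end{proof}

\subsection{Pure phases}

A phase is \textit{pure} if $M(kX)/k\to\E[M(X)]$ in probability for every gadget $X$. The same then holds for random gadgets. To see this, group the copies into identical deterministic blocks that contain the possible values in nearly the right proportions. The copies left over have a total norm which is an arbitrarily small multiple of $k$.

\begin{proposition}\label{prop:Pure}
In every phase, $M(kX)/k$ converges almost surely to a random variable $s_X$ for each gadget $X$. The conditional law of $W$ given all the $s_X$ is almost surely a pure phase, in which $\E[M(X)]=s_X$.
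\end{proposition}

\begin{proof}
Arrange the sites in infinitely many infinite rows and place the $j$'th copy of $X$ on row $j$. For $X$ on the first row, let $\Theta_XW$ be obtained from $W^X$ by deleting that row and moving the others up. A permutation-invariant law is a phase if and only if it is preserved by the countably many maps $\Theta_X$ with $X$ rational-valued. Since $M(kX)$ is a Birkhoff sum of $M(X)$ under $\Theta_X$, the limit $s_X$ exists and has mean $\E[M(X)]$.

Adding one gadget, or permuting finitely many sites, changes $M(kX)$ by an amount bounded in $k$. Hence $s_X$, defined everywhere as an upper limit, is invariant under all the maps $\Theta_Y$ and all finite permutations. These maps therefore preserve almost every conditional law given $(s_X)$, where $X$ runs through the rational-valued gadgets. Under such a law each $s_X$ is constant, and thus equal to $\E[M(X)]$. Uniform approximation extends this to all gadgets.
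\end{proof}

We call these conditional laws the \textit{pure components} of the phase.

\begin{proposition}\label{prop:Indep}
Consider a pure phase, and let $A_i$ be an event of the gadget $X_i$ for $i\leq r$. The gadgets may be random, in which case they are independent. Then, for $X_1\oplus\cdots\oplus X_r$,
\begin{align*}
\PP(\text{every optimum lies in }A_1\times\cdots\times A_r)&=\prod_ip^-(X_i,A_i)\,,\\
\PP(\text{some optimum lies in }A_1\times\cdots\times A_r)&=\prod_ip^+(X_i,A_i)\,.
\end{align*}
\end{proposition}

\begin{proof}
Assume first that $p^-(X_i,A_i)=p^+(X_i,A_i)=:p_i$ for all $i$, and put $X:=X_1\oplus\cdots\oplus X_r$. By stationarity, almost surely all optima of $kX$ agree on the copies at which $A_i$ holds. Let $N_i$ be the number of these copies. For $t$ of either sign,
$$tN_i\leq M(k(X+t\1_{A_i}))-M(kX)\,.$$
Divide by $k$, use purity and additivity, and let $t\to0$. This shows that $N_i/k\to p_i$ in probability. By symmetry and stationarity, both probabilities in the statement equal $\E[\prod_i(N_i/k)]$ for every $k$, and hence equal $\prod_ip_i$.

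In general, the assumption holds for the gadgets $X_i+t\1_{A_i}$ with $t$ outside a countable set. The first formula follows as $t\uparrow0$ and the second as $t\downarrow0$.
\end{proof}

\section{Vertices of high degree}\label{sec:Probes}

Throughout this section a pure phase is fixed. A \textit{probe} is the random gadget
$$B_k(\tau,b):=b\sum_{i=1}^Ns_i\tau_i\,,$$
where $b\in\{\pm1\}$ is an internal spin, $N\sim{\rm Poisson}(k)$, and the $s_i$ are independent uniform signs. For a gadget $Y$ on other sites we put
$$V(s;Y):=M\Big(\Big(\sum_{i=1}^Ns_i\tau_i\Big)\oplus Y\Big)\,.$$
The \textit{gap} of the probe is the symmetric random variable $D_k:=V(s;0)-V(-s;0)$.

Our first observation is that stationarity forces $V$ to be sensitive to noise. We call two sign vectors $s,s'$ \textit{$\theta$-correlated} if the pairs $(s_i,s_i')$ are independent, have uniform marginals and satisfy $\E[s_is_i']=\theta$.

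\begin{proposition}\label{prop:Noise}
Let $\cG$ be the $\sigma$-field generated by $W$ and $N$, and let $\lambda,\lambda'\in\mathbb R$.
\begin{enumerate}
\item[(a)] The function $g_\lambda(k):=\E[e^{\mathrm i\lambda D_k}]$ is non-negative and non-increasing in $k$.
\item[(b)] If $s,s'$ are $\theta$-correlated with $|\theta|<1$, then, for fixed gadgets $Y,Y'$,
$$\Cov\big(e^{\mathrm i\lambda V(s;Y)},e^{\mathrm i\lambda'V(s';Y')}\,\big|\,\cG\big)\to0\quad\text{in $L^1$, as }k\to\infty\,.$$
\item[(c)] If $Y$ and $Y'$ are both of the form $\pm\tau_1\pm\cdots\pm\tau_d$ on the same $d$ sites, then
$$\E\big[e^{\mathrm i\lambda V(s;Y)}-e^{\mathrm i\lambda V(s;Y')}\,\big|\,\cG\big]\to0\quad\text{in $L^2$, as }k\to\infty\,.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Given $\cG$, let $\widehat\varphi(S)$ be the Walsh coefficients of $\varphi(s):=e^{\mathrm i\lambda V(s;Y)}$. Take $\theta$-correlated $s,s'$ with $\theta\in[0,1]$. The sites with $s_i=s_i'$, together with $Y$, form a gadget common to $V(s;Y)$ and $V(s';Y)$. By \eqref{eq:Stat}, it can be removed without changing the law of their difference. The remaining sites carry opposite signs, and their number is Poisson with mean $(1-\theta)k/2$. Therefore
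\begin{equation}\label{eq:Spectral}
\E\Big[\sum_S\theta^{|S|}|\widehat\varphi(S)|^2\Big]=\E\big[\varphi(s)\overline{\varphi(s')}\big]=g_\lambda\big((1-\theta)k/2\big)\,.
\end{equation}
This proves (a). In particular $g_\lambda$ has a limit at infinity, so that for $|\theta|<1$,
$$\E\Big[\sum_{S\neq\emptyset}|\theta|^{|S|}|\widehat\varphi(S)|^2\Big]=g_\lambda\big((1-|\theta|)k/2\big)-g_\lambda(k/2)\to0\,.$$
Part (b) follows by expanding the covariance in the Walsh basis and using the Cauchy-Schwarz inequality.

For (c), regard the $d$ signs in $Y$ as further uniform variables of $\varphi$. Given $N$, the $N+d$ sites are exchangeable. The expected Walsh weight on the non-empty subsets of $d$ prescribed variables is thus at most $\E[d/(N+d)]$, which tends to zero.
\end{proof}

By (a), the characteristic functions of $D_k$ converge pointwise, and so the laws of $D_k$ converge vaguely. We call the phase \textit{flexible} if the limit is a probability measure, and \textit{rigid} otherwise.

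In the flexible case, probes obey the following exponential formula. Given a family of gadgets $(Y_a)_{a\in\{\pm1\}^L}$ on common sites, we write $LB_k+Y_b$ for the gadget that consists of $L$ independent probes on other sites, with spins $b=(b_1,\ldots,b_L)$, and the term $Y_b$.

\begin{proposition}\label{prop:Exponential}
Let the phase be flexible and non-trivial. Then there is a constant $y\in(0,\infty)$ with the following property. For every $d\geq0$ and every sequence $k\to\infty$, there are a subsequence and positive random variables $Z(Y)$, indexed by the functions $Y:\{\pm1\}^d\to\mathbb R$, such that
\begin{enumerate}
\item[(a)] $Z(0)=1$ and $e^{y\min(Y-Y')}\leq Z(Y)/Z(Y')\leq e^{y\max(Y-Y')}$,
\item[(b)] $Z(\pm\tau_1\pm\cdots\pm\tau_d)$ does not depend on the signs,
\item[(c)] for all $L\geq0$ and all families $(Y_a)$ of such functions, along the subsequence,
\begin{equation}\label{eq:Exponential}
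\E[M(LB_k+Y_b)]-\E[M(LB_k)]\to\frac1y\,\E\Big[\log\Big(2^{-L}\sum_aZ(Y_a)\Big)\Big]\,.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $D$ be the limit in law of $D_k$. If $D=0$, then $D_k=0$ for all $k$ by Proposition \ref{prop:Noise}(a), contrary to \eqref{eq:Nontrivial}. On the other hand, $\PP(|D|<t)>0$ for all $t>0$, because the law of $D$ and the function $(1-|x|/t)_+$ both have non-negative Fourier transforms. Thus $u(t):=\PP(D>-t)$ lies in $(1/2,1)$ for small $t>0$. Fix such a $t$ at which $u$ is continuous, and define $y_t>0$ by
$$e^{y_tt}=\frac{u(t)}{1-u(t)}\,.$$

The left-hand side of \eqref{eq:Exponential} is Lipschitz in $(Y_a)$. We pass to a subsequence along which it converges for all $L$ and $(Y_a)$, and call the limit $\Phi((Y_a))$. Fix $L$ and a finite set $\cY\ni0$ of functions, and put $z_0:=\max_{Y\in\cY}\|Y\|$.

The plan is to add $J$ auxiliary probes, each with a reward $t$ for the spin $+1$, and to locate the $m$'th best of their $2^J$ spin patterns. In this proof, ``with high probability'' and $o_{\PP}(1)$ refer to the limit $J\to\infty$ followed by $m\to\infty$.

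\smallskip
\textit{Step 1: A pairwise independent array.} Take a Poisson number of sites with mean $(L+J+1)k$. Give each a uniform sign $s_i$ and a uniform label $\ell(i)\in\{0,\ldots,L+J\}$. For $\omega=(a,\alpha)\in\{\pm1\}^L\times\{\pm1\}^J$ put $s_i^\omega:=s_i\omega_{\ell(i)}$, where $\omega_0:=1$. Then $V(s^\omega;Y)$ is the value of $L+J$ independent probes with spins fixed to $\omega$, in the presence of $Y$ and of the sites with label $0$. For $\omega\neq\omega'$ the vectors $s^\omega$ and $s^{\omega'}$ are $\theta$-correlated for some $|\theta|<1$. The label $0$ serves to exclude $\theta=-1$.

Subtract from all these values a conditional median of $V(s;0)$ given $\cG$. The difference of two conditionally independent copies of $V(s;0)$ is distributed as the gap of a probe, by the argument for \eqref{eq:Spectral}. By flexibility and the symmetrization inequality, the centred values are therefore tight as $k\to\infty$, and so are their conditional laws. Let $U_\omega(Y)$, $Y\in\cY$, be a limit point of the centred values, taken jointly with their conditional laws. From now on $\cG$ denotes the $\sigma$-field generated by the limits of these laws, and
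$$\pi_Y(x):=\PP(U_\omega(Y)>x\,|\,\cG)\,,$$
which does not depend on $\omega$. We have
\begin{equation}\label{eq:Sandwich}
\pi_Y(x)\leq\pi_{Y'}\big(x-\max(Y-Y')\big)\,.
\end{equation}
By Proposition \ref{prop:Noise}(c), $\pi_Y$ is the same for all $Y=\pm\tau_1\pm\cdots\pm\tau_d$. By Proposition \ref{prop:Noise}(b), $U_\omega(Y)$ and $U_{\omega'}(Y')$ are conditionally independent given $\cG$ for $\omega\neq\omega'$. Consequently, if we count exceedances of $\cG$-measurable levels by variables with distinct indices $\omega$, the conditional variance of the count is at most its conditional mean.

\smallskip
\textit{Step 2: Exponential tails.} Let $|\alpha|$ be the number of entries $+1$ of $\alpha$. Put
$$\psi_Y(x):=\sum_\alpha\pi_Y(x-t|\alpha|)=\sum_{j=0}^J\binom Jj\pi_Y(x-tj)\,,\qquad x_*:=\inf\{x:\psi_0(x)\leq m\}\,.$$
Then $\psi_0(x_*)\leq m<\psi_0(x_*-t)$. Given a small $\varepsilon>0$, call $\alpha$ \textit{atypical} if $\big||\alpha|/J-u(t)\big|>\varepsilon$, and let $\widetilde\psi_Y$ be the contribution of these $\alpha$ to $\psi_Y$. We claim that for fixed $\varepsilon$ and $z$,
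\begin{equation}\label{eq:Atypical}
\widetilde\psi_Y(x_*-z)\leq\sqrt m\qquad\text{with high probability.}
\end{equation}

Fix $a$, put $Q(\alpha):=U_{(a,\alpha)}(Y)+t|\alpha|$, and let $Q_{(j)}$ be the $j$'th largest of these numbers. By stationarity, their differences are limits in law of the corresponding differences for the $J$ rewarded probes alone. We need two facts.

First, for fixed $m$ the difference $Q_{(1)}-Q_{(2m+1)}$ is bounded in probability, uniformly in $J$. Indeed, choose $r$ with $2^r>2m$ and, for each pattern of the first $r$ probes, maximize $Q$ over the other probes. By stationarity, the difference of two such maxima is distributed as $D$ plus a constant of size at most $rt$.

Second, for fixed $z'$ the probability that an atypical $\alpha$ satisfies $Q(\alpha)>Q_{(1)}-z'$ tends to $0$ as $J\to\infty$. To see this, work at finite $k$ and let $\alpha^\pm$ be optimal for the rewards $t\pm t'$, where $t'>0$ is small and avoids a countable set. Every $\alpha$ within $z'$ of the maximum for the reward $t$ satisfies
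$$|\alpha^-|-z'/t'\leq|\alpha|\leq|\alpha^+|+z'/t'\,.$$
By Proposition \ref{prop:Indep}, $|\alpha^\pm|$ are binomial, with success probabilities tending to $u(t\pm t')$ as $k\to\infty$. The second fact now follows from the continuity of $u$ at $t$.

Suppose that $\widetilde\psi_Y(x_*-z)>\sqrt m$. Since $\psi_Y(x_*+z_0)\leq m$, Chebyshev's inequality shows that, with conditional probability $1-\cO(m^{-1/2})$, some atypical $\alpha$ has $Q(\alpha)>x_*-z$ while $Q_{(2m+1)}\leq x_*+z_0$. By the two facts, the probability of this configuration tends to zero as $J\to\infty$. This proves \eqref{eq:Atypical}.

Replacing $x$ by $x-t$ in $\psi_Y$ replaces $\binom Jj$ by $\binom J{j-1}$. For typical $j$ the ratio of these coefficients is $j/(J-j+1)=e^{y_tt}+\cO(\varepsilon)$. Applying \eqref{eq:Atypical} with $\varepsilon/2$ and $z+t$, we find that with high probability
$$\psi_Y(x-t)=\big(e^{y_tt}+\cO(\varepsilon)\big)\psi_Y(x)+\cO(\sqrt m)\qquad\text{for all }x\geq x_*-z\,.$$
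Since $\varepsilon$ is arbitrary, it follows that
\begin{equation}\label{eq:Level}
e^{-y_tt}-o_{\PP}(1)\leq\psi_0(x_*)/m\leq1\,.
\end{equation}
The same recursion shows that $\psi_0(x_*+jt)$ is of order $m$ for each fixed $j\in\mathbb Z$, and by \eqref{eq:Sandwich} so is $\psi_Y(x_*+jt)$. With $Z_t(Y):=\psi_Y(x_*)/\psi_0(x_*)$ we conclude that
\begin{equation}\label{eq:Tails}
\psi_Y(x_*+jt)=(1+o_{\PP}(1))\,\psi_0(x_*)\,Z_t(Y)\,e^{-y_tjt}\,,\qquad j\in\mathbb Z\,.
\end{equation}
By \eqref{eq:Sandwich} and \eqref{eq:Tails}, the variables $Z_t(Y)$ satisfy (a) with $y_t$ in place of $y$, up to a factor $e^{y_tt}+o_{\PP}(1)$. They satisfy (b) exactly.

\smallskip
\textit{Step 3: The $m$'th best pattern.} Let $Y_a\in\cY$ for all $a$. Put
$$R(\alpha):=\max_aU_{(a,\alpha)}(Y_a)+t|\alpha|\,,$$
and define $R^0$ in the same way with all $Y_a=0$. By additivity, $\Phi((Y_a))=\E[R_{(1)}-R^0_{(1)}]$. By stationarity, $R_{(1)}-R_{(m)}$ and $R^0_{(1)}-R^0_{(m)}$ have the same law. Their difference is bounded, so it has mean zero, as one sees by truncation. Hence
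\begin{equation}\label{eq:Rank}
\Phi((Y_a))=\E[R_{(m)}-R^0_{(m)}]\,.
\end{equation}

Let $x=x_*+jt$ with $j$ fixed. By Chebyshev's inequality, the number of pairs $(a,\alpha)$ with $U_{(a,\alpha)}(Y_a)+t|\alpha|>x$ is $(1+o_{\PP}(1))\sum_a\psi_{Y_a}(x)$. The pairs with atypical $\alpha$ are negligible by \eqref{eq:Atypical}. By pairwise independence, the conditional expected number of typical $\alpha$ that occur in more than one pair is at most
$$\Big(\sum_a\psi_{Y_a}(x)\Big)^2\Big/\min_{\alpha\text{ typical}}\binom J{|\alpha|}=o_{\PP}(1)\,.$$
Together with \eqref{eq:Tails}, this gives
$$\#\{\alpha:R(\alpha)>x_*+jt\}=(1+o_{\PP}(1))\,\psi_0(x_*)\,e^{-y_tjt}\sum_aZ_t(Y_a)\,.$$
In view of \eqref{eq:Level}, with high probability
$$-3t\leq R_{(m)}-x_*-\frac1{y_t}\log\sum_aZ_t(Y_a)\leq2t\,.$$
The same holds for $R^0$, where the sum equals $2^L$. We replace $(Z_t(Y))_{Y\in\cY}$ by a limit point in law, as $J\to\infty$ and then $m\to\infty$. Since $|R_{(m)}-R^0_{(m)}|\leq z_0$, equation \eqref{eq:Rank} yields
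\begin{equation}\label{eq:Approx}
\Big|\Phi((Y_a))-\frac1{y_t}\E\Big[\log\Big(2^{-L}\sum_aZ_t(Y_a)\Big)\Big]\Big|\leq5t\,.
\end{equation}

\smallskip
\textit{Step 4: The limit $t\to0$.} Apply \eqref{eq:Approx} with $L=1$ and the constant functions $Y_{+1}=x>0$ and $Y_{-1}=0$. We obtain
$$\E[(D+x)_+-D_+]=\frac1{y_t}\log\frac{1+e^{y_tx}}2+\cO(t)\,,$$
with an absolute implied constant. If $y_t\to\infty$ along a sequence $t\to0$, the left-hand side equals $x$, which forces $D=0$. If $y_t\to0$, it equals $x/2$ for all $x$, which is impossible for large $x$ as $D$ is finite. So $y_t$ has a limit point $y\in(0,\infty)$, and the same display shows that $y$ is determined by the law of $D$.

Finally, let $t\to0$ and $L\to\infty$, let $\cY$ increase to the set of all rational-valued functions, and take a limit point in law of the variables $Z_t(Y)$. By additivity, the formula for $L$ probes contains the formula for fewer probes. This proves (a)--(c) for rational-valued functions, and (a) extends them to all functions.
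\end{proof}

\begin{remark}\label{rem:Primal}
Add $x\1_{\{a\in A\}}$ to $Y_a$ in \eqref{eq:Exponential}. Both sides are convex in $x$, and the right-hand side is differentiable since $Z(Y+x)=e^{yx}Z(Y)$. Hence the one-sided derivatives at $0$ converge:
$$p^\pm\big(LB_k+Y_b,\{b\in A\}\big)\to\E\Big[\frac{\sum_{a\in A}Z(Y_a)}{\sum_aZ(Y_a)}\Big]\,.$$
\end{remark}

In the rigid case we use a second layer. A \textit{double probe} is the gadget
$$\widehat B:=rB_k+v(b_1+\cdots+b_r)$$
with a further internal spin $v$, its \textit{root}. Limits involving $\widehat B$ are taken as first $k\to\infty$ and then $r\to\infty$. The next result says that the roots of double probes act as frozen independent signs.

\begin{proposition}\label{prop:Rigid}
Let the phase be rigid. Let $(Y_a)_{a\in\{\pm1\}^L}$ be gadgets with the same sites and internal variables, and let $A$ be an event of these gadgets. Consider $X:=L\widehat B+Y_v$, where $v$ is the vector of roots. Then, for every $a$,
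\begin{align*}
\liminf p^-(X,\{v=a\}\cap A)&\geq2^{-L}p^-(Y_a,A)\,,\\
\limsup p^+(X,\{v=a\}\cap A)&\leq2^{-L}p^+(Y_a,A)\,.
\end{align*}
\end{proposition}

\begin{proof}
Let $\widehat D$ be the value of $\widehat B$ with $v=+1$ minus its value with $v=-1$. We first show that $|\widehat D|\to\infty$ in probability. Since the signs in a probe are symmetric, we may write the coupling as $v\sum_i\zeta_ib_i$ with independent uniform signs $\zeta_i$. In particular, $\widehat D$ is symmetric.

In the uncoupled system $rB_k$, let $D^{(i)}$ be the value with $b_i=+1$ minus the value with $b_i=-1$. It is distributed as $D_k$. Put $I:=\{i:|D^{(i)}|>2r\}$. If $i,j\in I$, the preferred values of $b_i$ and $b_j$ remain strictly optimal when each of them is penalized by $r$. Summing over the four possible pairs of values, Proposition \ref{prop:Indep} gives
$$\PP(i,j\in I)\leq\PP(|D_k|>r)^2\,,\qquad i\neq j\,.$$
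Both $\PP(|D_k|>r)$ and $\PP(|D_k|>2r)$ tend to the mass $\varepsilon>0$ lost in the vague limit. Hence $|I|/r\to\varepsilon$ in probability.

The coupling varies by at most $2r$, so it cannot change $b_i$ for $i\in I$. It follows that $\widehat D$ is the sum of $2\sum_{i\in I}\zeta_i\sgn D^{(i)}$ and a term that does not involve $(\zeta_i)_{i\in I}$. The bound $\cO(|I|^{-1/2})$ for the point probabilities of a simple random walk shows that $|\widehat D|\to\infty$.

Now fix $z>2\max_{a'}\|Y_{a'}\|$ and consider the decoupled gadgets
$$X^\pm:=\Big(\bigoplus_{l=1}^L\big(\widehat B\pm z\1_{\{v_l=a_l\}}\big)\Big)\oplus Y_a\,.$$
On $\{v=a\}$ we have $X^+-Lz=X=X^-+Lz$, and elsewhere $X^+-Lz<X<X^-+Lz$. So if every optimum of $X^-$ lies in $\{v=a\}\cap A$, the same holds for $X$. Also, an optimum of $X$ with $v=a$ is an optimum of $X^+$. By Proposition \ref{prop:Indep},
\begin{align*}
p^-(X,\{v=a\}\cap A)&\geq\PP(\widehat D>z)^L\,p^-(Y_a,A)\,,\\
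p^+(X,\{v=a\}\cap A)&\leq\PP(\widehat D\geq-z)^L\,p^+(Y_a,A)\,.
\end{align*}
Both probabilities involving $\widehat D$ tend to $1/2$.
\end{proof}

\section{A general comparison theorem}\label{sec:Comparison}

A \textit{signed tree} is a finite tree with a sign $J_{xx'}\in\{\pm1\}$ on each edge. Some of its leaves are identified with distinct sites. The other vertices, of which there is at least one, carry internal spins. We identify the tree with the gadget $\sum J_{xx'}\sigma_x\sigma_{x'}$, where the sum runs over the edges and $\sigma_x$ is the spin at $x$. Probes and double probes are random signed trees.

Two phases $\mu$ and $\mu'$ are \textit{compatible} if
$$p^-_\mu(T,A)\leq p^+_{\mu'}(T,A)\qquad\text{and}\qquad p^-_{\mu'}(T,A)\leq p^+_\mu(T,A)$$
for every signed tree $T$ and every event $A$ that depends only on the internal spins. By averaging, these inequalities extend to random signed trees. They say that the optimal spin patterns have the same frequencies in both phases, up to the way in which ties are broken.

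\begin{theorem}\label{thm:Comparison}
Let $\mu$ and $\mu'$ be compatible pure phases, at least one of which is non-trivial. Then $\E_\mu[M(T)]=\E_{\mu'}[M(T)]$ for every signed tree $T$.
\end{theorem}

\begin{proof}
Whenever Proposition \ref{prop:Exponential} is applied to both phases, we use a common subsequence.

\smallskip
\textit{Step 1: The phases are of the same type.} Join the roots $v,v'$ of two double probes by a positive edge, with $r$ odd, and let $A:=\{v=v'\}$. In the trivial phase every optimum satisfies all edges of the tree, so $p^\pm=1$. In a rigid phase, $p^\pm\to1/2$ by Proposition \ref{prop:Rigid}.

Consider a flexible non-trivial phase, and let $S,S'$ be the sums of the spins of the two groups of probes. Maximizing over $v,v'$ gives $|S|+|S'|+\sgn(SS')$. At an optimum, $v=v'$ if $SS'>0$, and $v\neq v'$ if $SS'<0$ and $|S|,|S'|\geq3$. By Remark \ref{rem:Primal}, the limiting law of $(S,S')$ is that of two simple random walks with $r$ steps, tilted by $e^{y(|S|+|S'|+\sgn(SS'))}$. Under this law, the probability that $|S|=1$ or $|S'|=1$ tends to zero as $r\to\infty$. Hence
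$$p^\pm\to\frac{e^y}{e^y+e^{-y}}\in(1/2,1)\,.$$
Compatible phases must give the same limit. So either both are rigid, or both are flexible and non-trivial with the same $y$.

\smallskip
Fix a signed tree $T$ with internal vertex set $\cV$ and $d$ sites. Let $J_i$ be the sign of the edge at site $i$, and let $T_0(\eta)$ be the contribution of the edges between internal vertices. For a field $h\in\mathbb Z^{\cV}$ put
$$Y_h(\tau):=\max_\eta\Big(T(\tau,\eta)+\sum_{x\in\cV}h_x\eta_x\Big)\,.$$
Then $M(Y_0)=M(T)$. If each $|h_x|$ exceeds the degree of $x$, the maximum is attained at $\eta=\sgn h$, and
\begin{equation}\label{eq:Pinned}
Y_h(\tau)=\|h\|_1+T_0(\sgn h)+\sum_{i=1}^dJ_i\sgn(h_{x(i)})\,\tau_i\,,
\end{equation}
where $x(i)$ is the neighbour of site $i$. We write $\mathbf e_x$ for the unit vector at $x$.

\smallskip
\textit{Step 2: The rigid case.} We claim that for all $h$ and $x$ the difference
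$$\E[M(Y_{h+\mathbf e_x})]-\E[M(Y_{h-\mathbf e_x})]$$
is the same in both phases. Otherwise, we may assume that it is larger than $2\beta$ in $\mu$ and smaller than $2\beta$ in $\mu'$, for some rational $\beta$. Take $n$ copies of $T$, each with the field $h$, where $\beta n$ is an integer. Join the copies of $x$ by positive edges to a new spin $w$, and put the field $-\beta n$ on $w$. The value with $w=+1$ minus the value with $w=-1$ is
$$M(nY_{h+\mathbf e_x})-M(nY_{h-\mathbf e_x})-2\beta n\,.$$
By purity, the event $\{w=+1\}$ has $p^-_\mu>1/2>p^+_{\mu'}$ for large $n$. Now replace each unit of field by a positive edge to the root of a new double probe. The result is a random signed tree, and a suitable pattern of the roots reproduces the fields. Proposition \ref{prop:Rigid} then contradicts compatibility, which proves the claim.

We increase the field from $0$ in steps of $2\mathbf e_x$ until all its entries are large. By \eqref{eq:Pinned} and additivity, the number
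$$\E[M(T)]-\sum_{i=1}^d\E[M(J_i\tau_1)]$$
is the same in both phases. If $T$ has one internal vertex and one site, then $M(T)=1$. So the numbers $\E[M(\pm\tau_1)]$ agree in the two phases, and the assertion follows.

\smallskip
\textit{Step 3: The flexible case.} For $x_1,\ldots,x_L\in\cV$, not necessarily distinct, put
$$Q(x_1,\ldots,x_L):=2^{-L}\sum_{a\in\{\pm1\}^L}Z(Y_{h(a)})\,,\qquad h(a):=\sum_{l=1}^La_l\mathbf e_{x_l}\,.$$
We claim that for each $x\in\cV$ the ratio
$$\rho:=\frac{Q(x_1,\ldots,x_L,x)}{Q(x_1,\ldots,x_L)}\in[e^{-y},e^y]$$
has the same law in both phases.

Join a probe to each $x_l$, join a new spin $w$ to $x$, and join an even number $r$ of further probes to $w$. All new edges are positive. Let $S$ be the sum of the spins of the last $r$ probes. Maximizing over $w$ and $\eta$ gives $Y_{h(a)}+1$ if $S=0$, and $Y_{h(a)+\sgn(S)\mathbf e_x}+|S|$ otherwise. By Remark \ref{rem:Primal}, the event $\{S=0\}$ satisfies
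$$p^\pm\to\E\Big[\frac{z_r}{z_r+\rho}\Big]\,,\qquad\text{where}\quad z_r:=\frac{e^y\,\PP(S_r=0)}{\E[e^{y|S_r|}\1_{\{S_r\neq0\}}]}$$
and $S_r$ is a simple random walk with $r$ steps. By compatibility, this limit is the same in both phases. The function $z\mapsto\E[z/(z+\rho)]$ is analytic near $0$, and $0<z_r\to0$. So its Taylor coefficients agree in the two phases. Up to signs, these are the moments of the bounded variable $1/\rho$, and the claim follows.

Let $Q_n$ be the value of $Q$ when each vertex of $\cV$ is listed $n$ times. Adding up the means of $\log\rho$, we see that $\E[\log Q_n]-\E[\log Z(Y_0)]$ is the same in both phases.

Now $Q_n$ is the average of $Z(Y_h)$ over a field $h$ whose entries are independent simple random walks with $n$ steps. Let $q_n$ be the average of $e^{y\|h\|_1}$, which is deterministic and common to both phases. Under the law of $h$ tilted by $e^{y\|h\|_1}$, the entries are independent and symmetric, and their absolute values tend to infinity in probability. Also, $Z(Y_h)e^{-y\|h\|_1}$ lies between $e^{-y\|T\|}$ and $e^{y\|T\|}$. By \eqref{eq:Pinned} and Proposition \ref{prop:Exponential}(a) and (b),
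$$\frac{Q_n}{q_n}\to Z(\tau_1+\cdots+\tau_d)\;2^{-|\cV|}\sum_\eta e^{yT_0(\eta)}$$
uniformly. Thus $\E[\log Z(Y_0)]-\E[\log Z(\tau_1+\cdots+\tau_d)]$ is the same in both phases. By \eqref{eq:Exponential} with $L=0$, this number equals
$$y\big(\E[M(T)]-d\,\E[M(\tau_1)]\big)\,.$$
As in Step 2, the tree with one internal vertex and one site shows that $\E[M(\tau_1)]$ agrees in the two phases. The theorem follows.
\end{proof}

\section{Application to the Erd\H{o}s-R\'enyi random graph\\ and proof of Theorems \ref{thm:Gnp}, \ref{thm:Gnm} and \ref{thm:Trees}}\label{sec:ER}

Let $G=G(n,p)$ with $np\to c>0$. By \eqref{eq:f},
$$\frac1n\,\E[H^*(G)]\to\phi:=2f(c)-c/2\,,$$
and $\phi<c/2$ if $c>1$.

We call a signed tree \textit{negative} if all its signs are $-1$. Attaching such a tree to a graph adds ordinary vertices and edges. Since $\max_w(-w\sigma_x-w\sigma_{x'})=1+\sigma_x\sigma_{x'}$, a positive edge can be replaced by a negative path of length two. It therefore suffices to check compatibility on negative trees.

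Let $T$ be a negative tree with internal vertex set $\cV$ and $d$ sites. An \textit{occurrence} of $T$ is an injective map from $\cV$ to $V(G)$ such that the edges of $G$ meeting the image form a copy of $T$ under this map, the sites being represented by distinct vertices outside the image. Let $\occ(G)$ be the number of occurrences. For an event $A$ of the internal spins, let $\occ_A(\sigma)$ be the number of occurrences on which $\sigma$ satisfies $A$.

The vertices in the image of an occurrence have bounded degree. Hence each vertex lies in the image of $\cO(1)$ occurrences, and changing one edge creates or destroys $\cO(1)$ of them. A direct count and \eqref{eq:Poincare} show that the bounded variable $\occ(G)/n$ converges in probability to a constant $\lambda_T>0$.

\begin{proposition}\label{prop:Frequencies}
Let $c>1$. There is a non-trivial pure phase $\mu_c$, depending only on $c$, with the following property. For all $T$ and $A$ as above and all $\varepsilon>0$, with probability tending to one, every $\sigma$ with $H_G(\sigma)\geq H^*(G)-\sqrt n$ satisfies
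$$p^-_{\mu_c}(T,A)-\varepsilon\leq\frac{\occ_A(\sigma)}{\occ(G)}\leq p^+_{\mu_c}(T,A)+\varepsilon\,.$$
\end{proposition}

\begin{proof}
Fix $\kappa>0$ with $\kappa c(1+c)<1$ and put $c':=(1-\kappa)c$. Mark each vertex independently with probability $\kappa$, and declare the unmarked vertices to be the ports. Let $G^*$ be the spanning sub-graph formed by the edges with a marked endpoint. Given the marks and $G^*$, the other edges form an Erd\H{o}s-R\'enyi graph on the ports.

The local limit of $G^*$ is a two-type Galton-Watson tree. In it, every vertex has ${\rm Poisson}(\kappa c)$ marked children, and a marked vertex also has ${\rm Poisson}(c')$ unmarked children. By the choice of $\kappa$, this tree is subcritical. Hence the number of components of $G^*$ isomorphic to a given finite marked tree $C$, divided by $n$, converges in probability to a constant $\nu_C$, and $\sum_C|C|\nu_C=1$.

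Let $C^\circ$ be the random gadget with negative edges obtained from $C$ by joining each port to ${\rm Poisson}(c')$ sites. For any law $\mu$ of a cavity function, define
$$\cB(\mu):=\sum_C\nu_C\,\E_\mu[M(C^\circ)]-\frac{c'(1-\kappa)}2\,\E_\mu[M(-\tau_1\tau_2)]\,.$$
This is the expectation of a bounded continuous function of $W$.

Call an occurrence \textit{marked} if the vertices in its image are marked and their outside neighbours are not. A given occurrence is marked with probability $\vartheta:=\kappa^{|\cV|}(1-\kappa)^d$. Marked occurrences are determined by the components of $G^*$. Let $\occ_A^*(\sigma)$ count those on which $A$ holds, and let $\cB_t$ be defined like $\cB$, with $t\occ_A^*$ added to each $C^\circ$.

\smallskip
\textit{Step 1: An upper bound.} We show that for every phase $\mu$ and every $t\in\mathbb R$,
\begin{equation}\label{eq:Interpolation}
\limsup_{n\to\infty}\frac1n\,\E\Big[\max_\sigma\big(H_G(\sigma)+t\occ^*_A(\sigma)\big)\Big]\leq\cB_t(\mu)\,.
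\end{equation}
Condition on the marks and $G^*$, and let $m$ be $c'/2$ times the number of ports. For $s\in[0,1]$, let $X_s$ be the gadget $H_{G^*}+t\occ_A^*$ with three kinds of additional negative edges:
\begin{itemize}
\item ${\rm Poisson}((1-s)m)$ edges between two independent uniform ports;
\item ${\rm Poisson}(2sm)$ edges between a uniform port and a new site;
\item ${\rm Poisson}((1-s)m)$ edges between two new sites.
\end{itemize}
For ports or unused sites $u,v$ and $x>0$, write $u\sim_xv$ if their spins agree in every configuration with value larger than $M(X_s)-x$. This is an equivalence relation. Adding the edge $uv$ changes $M(X_s)$ by $1-\int_0^2\1_{\{u\sim_xv\}}\,dx$. Hence
$$\frac d{ds}\E[M(X_s)]=m\int_0^2\big(\PP(u\sim_xu')+\PP(i\sim_xi')-2\,\PP(u\sim_xi)\big)\,dx\,,$$
where $u,u'$ are independent uniform ports and $i,i'$ are distinct unused sites.

The integrand is non-negative. Indeed, fix $L$ unused sites, and let $a_j$ and $b_j$ be the proportions of the ports and of these sites that lie in the $j$'th equivalence class. By exchangeability, the integrand equals $\E[\sum_j(a_j-b_j)^2]+\cO(1/L)$.

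Thus $\E[M(X_0)]\leq\E[M(X_1)]$. By additivity, $\E[M(X_1)]$ is the sum of $\E[M(C^\circ+t\occ_A^*)]$ over the components $C$ of $G^*$. In $X_0$, the edges between sites contribute $m\,\E[M(-\tau_1\tau_2)]$. The edges between ports can be coupled with those of $G$ so that the expected number of discrepancies is $o(n)$. Dividing by $n$ and using the convergence of the component counts gives \eqref{eq:Interpolation}. In particular, $\cB(\mu)\geq\phi$ for every phase.

\smallskip
\textit{Step 2: A phase attaining the bound.} Put $\nu:=\sum_C\nu_C$. Let $G_j$ consist of one isolated port, $j$ independent marked trees with law $(\nu_C/\nu)$, and ${\rm Poisson}(c'u/2)$ edges between independent uniform ports, where $u$ is the number of ports. Up to $o(j)$ vertices and edges in expectation, $G_j$ can be coupled with $G(n,c/n)$ for $n=\lfloor j/\nu\rfloor$. So for fixed $K$, the numbers $a_j:=\E[H^*(G_j+P_K)]$ satisfy $a_j/j\to\phi/\nu$. It follows that
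$$\liminf_{j\to\infty}\,(a_{j+1}-a_j)\leq\phi/\nu\,.$$

Let $C$ be the last tree of $G_{j+1}$ and $\ell$ its number of ports, so that $\E[\ell]=(1-\kappa)/\nu$. In $G_{j+1}$, the Poisson numbers of edges among the old ports, between old and new ports, and among the new ports have means
$$\frac{c'u}2-\frac{c'u\ell}{2(u+\ell)}\,,\qquad\frac{c'u\ell}{u+\ell}\,,\qquad\frac{c'\ell^2}{2(u+\ell)}\,.$$
Let $G_j^-$ be the part of $G_{j+1}$ on the old vertices. Outside an event of probability $o(1)$, the following can be arranged. The graph $G_{j+1}$ is $G_j^-$ with $C^\circ$ attached, the graph $G_j$ is $G_j^-$ with ${\rm Poisson}(c'\ell/2)$ further edges, and $P_K$ is attached to the same ports in both. Moreover, given $C$, the law of $G_j^-$ with any fixed number of further edges is within $o(1)$ of the law of $G_j$ in total variation. All increments involved are uniformly integrable, so \eqref{eq:Increment} gives
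$$a_{j+1}-a_j=\frac1\nu\,\cB(\text{law of }W_{G_j,K})+o(1)\,.$$

For each $K$ we can therefore choose $j$ such that this law has $\cB\leq\phi+1/K$. By Proposition \ref{prop:Existence}, there is a phase with $\cB\leq\phi$. By Step 1, almost all of its pure components have $\cB=\phi$. Let $\mu_*$ be one of them. It is non-trivial, since the trivial phase has $\cB=c/2>\phi$.

\smallskip
\textit{Step 3: The phase $\mu_c$.} Let $\Gamma$ be the random gadget $C^\circ$, where $C$ is the Galton-Watson tree above, started from an unmarked root. In the phase $\mu_*$, take $L$ copies of $\Gamma$. For $\tau\in\{\pm1\}^L$, consider the value of $L\Gamma$ with the root spins fixed to $\tau$, minus $M(L\Gamma)$. By stationarity, the laws of these functions of $\tau$ are consistent in $L$. They define the law $\mu_c$ of a cavity function.

A gadget in $\mu_c$ corresponds to the random gadget in $\mu_*$ obtained by replacing each site with the root of a copy of $\Gamma$. Hence $\mu_c$ inherits stationarity and purity from $\mu_*$. With positive probability, $\Gamma$ is a single port joined to a single site. So $\mu_c$ is non-trivial by \eqref{eq:Nontrivial}.

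Marked occurrences of $T$ have asymptotic density $\vartheta\lambda_T$. By the branching property, the gadget $C^\circ$ seen from a typical marked occurrence is $T$ with each site replaced by an independent copy of $\Gamma$. The right derivative of $M(C^\circ+t\occ_A^*)$ at $0$ is at most the number of marked occurrences at which $A$ holds in some optimum. The left derivative is at least the number at which it holds in every optimum. By dominated convergence, as $t\downarrow0$,
\begin{equation}\label{eq:Derivative}
\begin{aligned}
\cB_t(\mu_*)&\leq\phi+t\vartheta\lambda_T\,p^+_{\mu_c}(T,A)+o(t)\,,\\
\cB_{-t}(\mu_*)&\leq\phi-t\vartheta\lambda_T\,p^-_{\mu_c}(T,A)+o(t)\,.
\end{aligned}
\end{equation}

Averaging over the marks and using Jensen's inequality, we may replace $\occ_A^*$ by $\vartheta\occ_A$ on the left-hand side of \eqref{eq:Interpolation}. The resulting maximum has variance $\cO(n)$ by \eqref{eq:Poincare}, and so has $H^*(G)$. So for fixed $t$, with probability tending to one, every $\sigma$ as in the statement satisfies
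$$t\vartheta\occ_A(\sigma)\leq n\big(\cB_t(\mu_*)-\phi+o(1)\big)\,.$$
It remains to apply this for small $t$ of both signs and to use \eqref{eq:Derivative}.
\end{proof}

For $c\leq1$ we let $\mu_c$ be the trivial phase. We can now show that the gain from attaching a forest does not depend on the realization of $G$.

\begin{proposition}\label{prop:SelfAveraging}
Let $c>0$, and let $X$ be a finite $\oplus$-sum of negative trees. Then
$$\lim_{K\to\infty}\limsup_{n\to\infty}\E\Big[\Big(\E\big[H^*(G+P_K+X)-H^*(G+P_K)\,\big|\,G\big]-\E_{\mu_c}[M(X)]\Big)^2\Big]=0\,.$$
\end{proposition}

\begin{proof}
If $c\leq1$, then with probability tending to one all vertices at which $X$ and $P_K$ are attached lie in different components of $G$. The spins in a component can be reversed at no cost, so $W_{G,K}$ vanishes on the sites of $X$. This proves the assertion.

Let $c>1$ and suppose that the assertion fails. The conditional expectation is bounded by $\|X\|$. So there is $\beta>0$ such that, for infinitely many $K$ and for infinitely many $n$ for each of them, it deviates from $\E_{\mu_c}[M(X)]$ by at least $\beta$ in a fixed direction, on a set of graphs of probability at least $\beta$. Condition $G$ on this set, and let $\mu$ be a limit point of the laws of $W_{G,K}$, as first $n\to\infty$ and then $K\to\infty$. By Proposition \ref{prop:Existence} and a diagonal argument, $\mu$ is a phase. By \eqref{eq:Increment},
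$$\E_\mu[M(X)]\neq\E_{\mu_c}[M(X)]\,.$$
We show that almost every pure component of $\mu$ is compatible with $\mu_c$. This contradicts Theorem \ref{thm:Comparison}.

Fix $T$, $A$, $k$, $K$ and $\varepsilon>0$. Attach $kT$ and $P_K$ to the unconditioned graph $G$, choose a maximizing configuration uniformly, and let $N_A$ be the number of copies of $T$ on which it satisfies $A$. We claim that
\begin{equation}\label{eq:Planting}
\limsup_{n\to\infty}\PP\Big(\frac{N_A}k\notin\big[p^-_{\mu_c}(T,A)-\varepsilon,\;p^+_{\mu_c}(T,A)+\varepsilon\big]\Big)\leq2e^{-2\varepsilon^2k}\,.
\end{equation}

Put $G':=G(n+k|\cV|,p)$. Call a $k$-tuple of occurrences in $G'$ \textit{separated} if the corresponding copies of $T$, including their outside neighbours, are vertex-disjoint. The expected number of separated tuples is $(1+o(1))(\lambda_Tn)^k$. Given that $k$ prescribed maps form a separated tuple, $G'$ is distributed as $G$ with $kT$ attached at distinct uniform vertices, and $P_K$ avoids their images with probability $1-o(1)$.

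Let $\sigma$ be a uniformly chosen maximizer for $G'+P_K$. Call a tuple \textit{bad} if the proportion of its entries on which $\sigma$ satisfies $A$ lies outside the interval in \eqref{eq:Planting}. By symmetry, the probability in \eqref{eq:Planting} is, up to $o(1)$, the expected number of bad separated tuples divided by $(\lambda_Tn)^k$. Since $H_{G'}(\sigma)\geq H^*(G')-2\|P_K\|$, Proposition \ref{prop:Frequencies} applies to $\sigma$. By Hoeffding's inequality, with probability tending to one the bad tuples form a fraction at most $2e^{-2\varepsilon^2k}+o(1)$ of all $\occ(G')^k$ tuples. As $\occ(G')/n$ is bounded and converges to $\lambda_T$, we obtain \eqref{eq:Planting}.

For $t>0$ we have
$$M(kT)-M(k(T-t\1_A))\leq tN_A\leq M(k(T+t\1_A))-M(kT)\,.$$
Our conditioning multiplies the bound in \eqref{eq:Planting} by at most $1/\beta$, and the bound does not depend on $K$. We pass to $\mu$, and then let $k\to\infty$ and $\varepsilon\to0$. In the notation of Proposition \ref{prop:Pure}, $\mu$-almost surely,
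$$s_T-s_{T-t\1_A}\leq t\,p^+_{\mu_c}(T,A)\,,\qquad s_{T+t\1_A}-s_T\geq t\,p^-_{\mu_c}(T,A)$$
for all $T$, $A$ and rational $t>0$. Dividing by $t$ and letting $t\to0$ gives the required compatibility.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Trees}]
For a graph $\Gamma$ without isolated vertices and a function $F$ of $G$, put
$$w_\Gamma(F):=\sum_{S\cong\Gamma}(pq)^{|S|}\widehat F(S)^2\,.$$
If $F$ is invariant under relabelling, then $\widehat F(S)=:\widehat F(\Gamma)$ is the same for all $S\cong\Gamma$. Since $0\leq\Delta_e\mc\leq1$, we have $|\widehat{\mc}(\Gamma)|\leq2^{e(\Gamma)-1}$, and \eqref{eq:Poincare} gives
\begin{equation}\label{eq:HighOrder}
\sum_{e(\Gamma)>L}w_\Gamma(\mc)\leq\frac{n^2p}{2L}\,.
\end{equation}
It therefore suffices to show that $\widehat{\mc}(T)$ converges to a limit $\delta_T(c)$ for each tree $T$, and that $w_\Gamma(\mc)=o(n)$ for every other non-empty $\Gamma$.

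If no component of $\Gamma$ is a tree, then $\Gamma$ has at least as many edges as vertices. In this case $w_\Gamma(\mc)=\cO(1)$.

Otherwise, $\Gamma$ is the disjoint union of a tree $T$ on $k$ vertices and a possibly empty graph $\Gamma'$. We replace $\mc$ by the relabelling-invariant function
$$\mc_K(G):=\tfrac12\big(e(G)+\E[H^*(G+P_K)\,|\,G]\big)\,.$$
For fixed $K$ it differs from $\mc$ by $\cO(1)$. So $w_\Gamma^{1/2}$ changes by $\cO(1)$, and the coefficient of a tree changes by $\cO(n^{-1/2})$.

Place $T$ on the last $k$ vertices. Let $G_0$ be the graph induced by the other vertices, and put $\Psi:=\E[\Delta_T\mc_K\,|\,G_0]$. For $S\subseteq E(T)$, let $X_S$ be the forest on $V(T)$ with edge set $S$, in which every vertex is also joined to ${\rm Poisson}(c)$ sites and all edges are negative. With probability $1-o(1)$, the last $k$ vertices span no edge outside $T$, are not touched by $P_K$, and have neighbourhoods that can be coupled with these sites. Hence, uniformly in $G_0$,
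$$\Psi=\tfrac12\1_{\{k=2\}}+\tfrac12\sum_{S\subseteq E(T)}(-1)^{e(T)-|S|}\,\E\big[H^*(G_0+P_K+X_S)-H^*(G_0+P_K)\,\big|\,G_0\big]+o(1)\,.$$
We apply Proposition \ref{prop:SelfAveraging} to each value of $X_S$ and use dominated convergence. This gives $\lim_K\limsup_n\E[(\Psi-\delta_T(c))^2]=0$, where
$$\delta_T(c):=\tfrac12\1_{\{k=2\}}+\tfrac12\sum_{S\subseteq E(T)}(-1)^{e(T)-|S|}\,\E_{\mu_c}[M(X_S)]\,.$$

If $\Gamma'$ is empty, then $\widehat{\mc_K}(T)=\E[\Psi]$, and so $\widehat{\mc}(T)\to\delta_T(c)$. If not, then $\widehat{\mc_K}(\Gamma)=\widehat\Psi(\Gamma')$. There are at most $n^k$ ways to place $T$, so
$$w_\Gamma(\mc_K)\leq n^kp^{k-1}\,w_{\Gamma'}(\Psi)\leq n\,(np)^{k-1}\Var[\Psi]\,.$$
Letting $n\to\infty$ and then $K\to\infty$ shows that $w_\Gamma(\mc)=o(n)$. This proves the expansion. By orthogonality, it also proves that $\Var[F_n]/n$ converges to the stated series $\gamma(c)$.

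The convergence $\widehat{\mc}(T)\to\delta_T(c)$ holds for every sequence with $np\to c$. Therefore $\delta_T$ is continuous, and for $p=c/n$ the convergence is locally uniform in $c$. Since
$$\frac d{dc}\,\frac{\E[\mc(G(n,c/n))]}n=\frac{n-1}{2n}\,\widehat{\mc}(K_2)\,,$$
the function $f$ is continuously differentiable with $f'=\delta_{K_2}/2$. The formula for $\gamma_0$ is established in the proof of Theorem \ref{thm:Gnm} below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Gnp}]
By \eqref{eq:Poincare}, $\gamma(c)\leq c/2$. An edge added at an isolated vertex increases the maximum cut by one. Thus $\delta_{K_2}(c)\geq e^{-c}$ and $\gamma(c)>0$.

The tree sums $n^{-1/2}\sum_{S\cong T}\xi_S$ are jointly asymptotically normal \cite{Jan}. We recall the short argument. For copies $S_1,\ldots,S_r$ of fixed trees, the joint cumulant of $\xi_{S_1},\ldots,\xi_{S_r}$ vanishes unless their union is connected. If the union is connected with $j$ edges, the cumulant is $\cO(p^j)$, and there are $\cO(n^{j+1})$ such tuples. So the normalized cumulants of order $r\geq3$ are $\cO(n^{1-r/2})$.

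Together with Theorem \ref{thm:Trees}, this shows that $(F_n-\E[F_n])/\sqrt n$ converges in distribution to $\sqrt{\gamma(c)}\,\mathcal N$. As the limit law is continuous, the Kolmogorov distance tends to zero.

For the local statement, split the vertices into two nearly equal parts $V_1$ and $V_2$. Let $V_3\subseteq V_2$ consist of the vertices with no neighbour in $V_2$ and at most one neighbour in $V_1$. By \eqref{eq:Poincare}, $|V_3|$ is at least a fixed positive multiple of $n$ with probability $1-\cO(1/n)$. Given $V_3$ and $G-V_3$, the degrees in $V_3$ are independent Bernoulli variables whose parameter tends to $c/(2+c)$. Moreover, $\mc(G)$ is $\mc(G-V_3)$ plus the sum of these degrees. Hence, for some $\varepsilon>0$,
$$\big|\E[e^{\mathrm i\lambda F_n}]\big|\leq e^{-\varepsilon\lambda^2n}+\cO(1/n)\,,\qquad|\lambda|\leq\pi\,.$$
The local limit theorem follows from this bound and the central limit theorem by Fourier inversion.
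\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Gnm}]
Put $p:=m/\binom n2$ and $\delta:=\delta_{K_2}(c)$. Define
$$\gamma_0(c):=\sum_{T\neq K_2}\frac{c^{e(T)}}{\aut(T)}\,\delta_T(c)^2=\gamma(c)-2cf'(c)^2\,.$$
The tree sum belonging to $K_2$ is $e(G)-m$. By the preceding proof,
$$\frac1{\sqrt n}\big(e(G)-m,\;F_n-\E[F_n]-\delta(e(G)-m)\big)$$
converges in distribution to a pair of independent centred Gaussian variables with variances $c/2$ and $\gamma_0(c)$.

Realize $G$ and $G(n,m)$ as initial segments of one uniformly random ordering of the potential edges, so that $G(n,m)$ is independent of $e(G)$. The event $|e(G)-m|\leq\varepsilon\sqrt n$ has a positive limiting probability, and on it $|F_n-F_{n,m}|\leq\varepsilon\sqrt n$. Conditioning on this event and letting $\varepsilon\to0$, we find that
$$\frac{F_{n,m}-\E[F_n]}{\sqrt n}\overset d\longrightarrow\sqrt{\gamma_0(c)}\,\mathcal N\,.$$
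By Azuma's inequality, $(F_{n,m}-\E[F_{n,m}])/\sqrt n$ has uniformly sub-Gaussian tails. Hence $\E[F_{n,m}]-\E[F_n]=o(\sqrt n)$ and $\Var[F_{n,m}]/n\to\gamma_0(c)$.

It remains to show that $\gamma_0(c)>0$. If an edge $e$ of $G$ is left uncut by a maximum cut, then $\Delta_e\mc=0$. Therefore
$$\binom n2p\,\big(1-\widehat{\mc}(K_2)\big)\geq\E[e(G)-\mc(G)]\,,$$
which gives $\delta\leq2f(c)/c<1$. On the other hand, $\Delta_{uv}\mc=1$ if $u$ lies on no edge other than $uv$. Taking the conditional expectation of the chaotic decomposition of $\Delta_{uv}\mc$ on this event, we get
$$1=\sum_{j=0}^{n-2}\binom{n-2}j(-p)^j\,\widehat{\mc}(K_{1,j+1})\longrightarrow\sum_{j=0}^\infty\frac{(-c)^j}{j!}\,\delta_{K_{1,j+1}}(c)\,.$$
The passage to the limit is justified by $|\widehat{\mc}(K_{1,j+1})|\leq2^j$. The term with $j=0$ equals $\delta<1$. So some star with at least two edges has a non-zero coefficient, and $\gamma_0(c)>0$.
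\end{proof}

\end{document}
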